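\documentclass[10pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}

\newcommand\ZZ{{\mathbb Z}}
\newcommand\RR{{\mathbb R}}
\newcommand\PP{{\mathbb P}}
\newcommand\EE{{\mathbb E}}
\newcommand\ve{\varepsilon}
\newcommand\one{{\mathbf 1}}
\newcommand{\mc}[1]{{\mathcal #1}}

\begin{document}
\title[The Lifshitz law for the long-range Ising chain]{The Lifshitz law for the long-range Ising chain at every subcritical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a hydrodynamic limit for the Glauber dynamics of the Ising chain with couplings $\beta|x-y|^{-1-s}$, $0<s<1$. The temperature is fixed, and we only assume that the spontaneous magnetization is positive. A droplet of the minus phase of length $2N$ is created by a weak magnetic field and then released. On the time scale $N^{1+s}$ its two walls follow an ordinary differential equation, and its rescaled radius converges to $(1-t/t_*)_+^{1/(1+s)}$. The lifetime $t_*$ is determined by a mobility, which we characterize through a cell problem for a single domain wall. We show that this problem has a unique solution, up to normalization, without using any spectral gap estimate.
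\end{abstract}

\maketitle

\section{Introduction}

A droplet of one phase of a ferromagnet, surrounded by the other phase, shrinks and disappears. In the theory going back to Lifshitz \cite{Lif}, the velocity of its boundary is the product of a thermodynamic force and a mobility. The derivation of such a law from the stochastic Ising model is a classical problem, formulated in detail by Spohn \cite{Spo}.

Derivations are available when the thermal fluctuations of the bulk are absent or are scaled away. This is the case for the planar model at zero temperature \cite{LST}, for Kac potentials of diverging range \cite{DOPT,KS} and for effective interface models \cite{FS}. For a fixed interaction and a fixed positive temperature, the results in the literature are bounds on relaxation times, such as the polynomial bound of Ganguly and Gheissari for the planar model \cite{GG}. We know of no derivation of the equation of motion in that regime.

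Here we study the problem for Dyson's chain \cite{Dys}, whose couplings are $\beta|x-y|^{-1-s}$ with $0<s<1$. Two domain walls at distance $r$ attract each other with a force of order $r^{-s}$. The predicted law is therefore $\dot r=-c\,r^{-s}$, and it underlies the theory of coarsening for this model \cite{LC,RB,CLP}. It has been established for deterministic nonlocal phase field equations \cite{DFV,PV}. For the spin system, the equilibrium position of a wall was analyzed at low temperature in \cite{CMPR}.

We derive this law from the Glauber dynamics at every temperature at which the chain is magnetized. The proof has three main ingredients. First, the force on a droplet is computed by translating the whole configuration along a path of spin flips. Second, the law of the process has a monotone density, so that the probability current has a sign. This forces the current to concentrate near the walls. Third, the current seen from a wall converges to a harmonic one-form. A Perron--Frobenius argument shows that there is only one such form. It replaces the spectral gap estimate of the non-gradient method \cite{KL}.

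Several tools come from earlier work. We use the energy estimate of \cite{GPV}, the preservation of monotone densities as in \cite{PW}, and the forward-backward decomposition of \cite{LZ}. That a translation has bounded energy cost in one dimension is in the spirit of \cite{BLP}. Positivity of the Laplacian on one-forms is known for ferromagnets with continuous spins \cite{HS}. Our equilibrium estimates rely on Raoufi's theorem \cite{Rao}, on Gaussian domination \cite{FILS}, and on a Hubbard--Stratonovich decomposition like the one in \cite{BB}.

We treat one droplet prepared in local equilibrium. We do not treat deterministic initial configurations, and we do not identify the mobility with a Green--Kubo integral.

Section \ref{sec:results} contains the model, the definition of the mobility and the two theorems. They are proved in Section \ref{sec:hydro}, assuming some equilibrium estimates and a uniqueness lemma. These are established in Sections \ref{sec:eq} and \ref{sec:uniq}, which do not use the dynamics. A mixing estimate in a positive field is deferred to the appendix.

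\section{Statement of results}\label{sec:results}

\subsection{The model}
Fix $s\in(0,1)$ and $\beta>0$. Let $K(z)=\beta|z|^{-1-s}$, $J_{xy}=K(x-y)$ for $x\ne y$, and $J_{xx}=0$. For $\sigma\in\Omega=\{-1,1\}^\ZZ$ we put $\eta_x=(1+\sigma_x)/2$ and $(\tau_z\sigma)_x=\sigma_{x+z}$. The configurations $\sigma^x$ and $\sigma^{x,\pm}$ are obtained by flipping the spin at $x$ and by setting it to $\pm1$. We write $\partial_xg(\sigma)=g(\sigma^{x,+})-g(\sigma^{x,-})$. The Glauber dynamics in the field $h=(h_x)$ has generator
\[
L^hg=\sum_x(p_x^h-\eta_x)\,\partial_xg,\qquad
p_x^h=\Big(1+\exp\Big\{-2h_x-2\sum_yJ_{xy}\sigma_y\Big\}\Big)^{-1}.
\]
Its flip rates are $c_x^h=|p_x^h-\eta_x|$. We omit $h$ when it vanishes. A $\sigma$-finite measure $\nu$ is \emph{Gibbs} if $c_x\nu$ is invariant under $\sigma\mapsto\sigma^x$ for every $x$. Its conditional laws on finite sets are then the usual Gibbs distributions.

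Let $\mu$ be the plus state. Throughout the paper we assume that
\[
m:=\mu(\sigma_0)>0.
\]
For an integrable function $\phi$ with compact support we set
\[
h^\phi_x=N^{1-s}\int_{(x-1)/N}^{x/N}\phi,\qquad
d\mu^\phi=w_\phi\,d\mu,\qquad w_\phi\propto\exp\Big\{\sum_xh_x^\phi\sigma_x\Big\}.
\]

A \emph{profile} is an element of the unit ball of $L^\infty(\RR)$, which is compact and metrizable in the weak-$*$ topology. Inequalities between profiles hold almost everywhere. The profile of $\sigma$ around $z$ at scale $R$ is $\sigma^{z,R}(x)=\sigma_{z+\lceil Rx\rceil}$. \emph{Droplets} and \emph{steps} are the profiles
\[
u_{a,b}=m-2m\one_{(a,b)}\quad(a\le b),\qquad u_a=m-2m\one_{(a,\infty)}.
\]
Finally, let
\[
\kappa(d)=2m\int_d^\infty K=\frac{2\beta m}{s}\,d^{-s},\qquad\lambda_0=\frac{2\beta m}{s(1-s)},
\]
and fix $\lambda>\lambda_0$. Note that $\kappa(d)<\lambda d^{-s}$. A quantity is \emph{negligible} if it decays faster than every power of the large parameter at hand.

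\subsection{The cell problem}
Define $S_z$ by $S_0=0$ and $S_z-S_{z-1}=\sigma_z$. Let $\Omega_*$ be the set where $S_z/|z|\to-m$ as $z\to\pm\infty$. On $\Omega_*$, the \emph{position of the wall} $X$ is the last maximizer of $S$. It is an increasing function of $\sigma$. The \emph{width} $\rho$ is the least integer larger than $12/m$ such that $S_{X+z}-S_X\le-m|z|/2$ for all $|z|\ge\rho$. One or two flips move $X$ by less than $\rho$. A flip moves $X$ only if it occurs between the old and the new position. In particular,
\begin{equation}\label{eq:dX}
0\le\partial_xX\le\rho\,\one_{\{|x-X|\le\rho\}}.
\end{equation}
The distance from a profile to the step $u_0$ is measured by
\[
\Delta(u)=\sup_{|z|\le1}\Big|\int_0^zu+m|z|\Big|.
\]

\begin{definition}
A wall measure is a translation invariant Gibbs measure $\nu$ on $\Omega_*$ such that:
\begin{enumerate}[i)]
\item its restriction $\nu_0$ to $\{X=0\}$ is a probability measure;
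\item $\nu_0(\Delta(\sigma^{0,R})>\ve)$ is negligible as $R\to\infty$, for every $\ve>0$.
\end{enumerate}
\end{definition}
By ii), the width has all its moments under $\nu_0$.

\begin{definition}\label{def:form}
A harmonic form is a family $\theta_x=\theta_0\circ\tau_x$, $x\in\ZZ$, such that:
\begin{enumerate}[i)]
\item $\theta_0\in L^1(\nu)\cap L^2(\nu)$ is non-negative and does not depend on $\sigma_0$;
\item $\partial_y\theta_x=\partial_x\theta_y$ for all $x,y$;
\item $\sum_x(p_x-\eta_x)\theta_x=0$ $\nu$-almost everywhere.
\end{enumerate}
For a family of functions $g=(g_x)$ we write
$\langle\theta,g\rangle=\sum_x\nu_0\big[(1-\eta_x)p_x\theta_xg_x\big]$.
\end{definition}
The series in iii) converges absolutely, because $\sum_x\nu_0(\theta_x)=\nu(\theta_0)$. The next lemma is proved in Section \ref{sec:uniq}.

\begin{lem}\label{lem:uniq}
There is at most one wall measure, and any two harmonic forms are proportional.
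\end{lem}

Let $\iota_x\sigma$ be obtained by moving the spins of $[x,\infty)$ one step to the right and putting a plus at $x$. Under $\iota_0$ the formal sum $\sum_{x<y}J_{xy}(\sigma_x\sigma_y-1)$ changes by
\[
\sum_{x<0\le y}(J_{x,y+1}-J_{xy})(\sigma_x\sigma_y-1)+\sum_yJ_{0y}\big((\iota_0\sigma)_y-1\big),
\]
which converges uniformly. Compare the Gibbs distributions with plus boundary condition on $[-n,n]$ and on $[-n,n+1]$, and let $n\to\infty$. This shows that the image of $\mu$ under $\iota_0$ is $\varrho\mu$, for a continuous function $\varrho$ vanishing on $\{\sigma_0=-1\}$. We put
\begin{equation}\label{eq:zeta}
\zeta_x=(\varrho\circ\tau_{x+1}-\varrho\circ\tau_{x-1})/p_x .
\end{equation}
These functions are continuous and uniformly bounded.

\subsection{Main results}

\begin{thm}[Mobility]\label{thm:M}
There exist a wall measure and a non-zero harmonic form $\theta$. The number
\[
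M=2\,\frac{\langle\theta,1\rangle}{\langle\theta,\zeta\rangle}
\]
depends only on $\beta$ and $s$, and $0<M<\infty$.
\end{thm}

The solution of $\dot r=-M\kappa(2r)$ with $r(0)=1$, stopped at zero, is
\[
r(t)=\Big(1-\frac t{t_*}\Big)_+^{1/(1+s)},\qquad t_*=\frac{2^{s-1}s}{(1+s)\beta mM}.
\]

\begin{thm}[Hydrodynamic limit]\label{thm:hydro}
Let $\psi$ be an integrable function which vanishes outside $[-1,1]$ and satisfies $\psi(x)\ge\lambda|x|^{-s}$ on $[-1,1]$. Let $\sigma(\cdot)$ be the Glauber dynamics in zero field started from $\mu^{-\psi}$. Then, for all $T,\delta>0$ and every continuous function $G$ with compact support,
\[
\lim_{N\to\infty}\PP\bigg(\sup_{t\le T}\bigg|\frac1N\sum_xG\big(\tfrac xN\big)\sigma_x(tN^{1+s})-\int G\,u_{-r(t),r(t)}\bigg|>\delta\bigg)=0.
\]
\end{thm}

\section{Proof of Theorems \ref{thm:M} and \ref{thm:hydro}: Hydrodynamic limit}\label{sec:hydro}

\subsection{Heuristics}
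The wall of a step feels no field, by symmetry. In the droplet $u_{a,b}$, the plus phase beyond $b$ creates at $a$ the field $N^{-s}\kappa(b-a)$. If a wall in a weak field $h$ has velocity $Mh$, we obtain the equation for $r$.

Translation invariance only gives access to the external force acting on the whole droplet. We therefore study auxiliary droplets whose right wall is held almost at rest by a field. In Subsection \ref{sub:end} we enclose the original process between four of them.

\subsection{Equilibrium estimates}
The three lemmas of this subsection are proved in Section \ref{sec:eq}.

\begin{definition}\label{def:S}
Let $\phi$ be locally integrable. A profile is forbidden for $\phi$ if it has a neighbourhood $U$ with the following property. There are $A,c>0$ such that, for all large $R$,
\begin{equation}\label{eq:forb}
\pi(\sigma^{0,R}\in U)\le e^{-cR^{1-s}}
\end{equation}
whenever $\pi$ has a decreasing density with respect to a Gibbs distribution on $[-AR,AR]$, with any boundary condition and any field such that $\int_{-A}^A|R^sh_{\lceil Rx\rceil}-\phi(x)|dx\le c$. We denote by $\mc S_\phi$ the closed set of profiles which are not forbidden.
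\end{definition}

By a finite covering, \eqref{eq:forb} also holds for every compact set $U$ disjoint from $\mc S_\phi$.

A profile $u$ is \emph{minus-like} at $(z,R)$ if $\int_I(u+m)\le\ve_0R$ for every interval $I\subset[z-R,z+R]$. It is \emph{plus-like} if $-u$ is minus-like. We use the same words for a configuration $\sigma$, identified with $\sigma^{0,1}$. The constant $\ve_0\in(0,m/2)$ is fixed by the following lemma.

\begin{lem}\label{lem:sub}
If $\ve_0$ is small enough, every $u\in\mc S_\phi$ has the following properties, as well as their mirror images.
\begin{enumerate}[i)]
\item $u\le m$.
\item If $u$ is minus-like at $(z,R)$ and $\phi\le R^{-s}$ on $[z-R,z+R]$, then $u\le-m$ on $[z-R/2,z+R/2]$.
\item Suppose that $\phi$ is continuous at $a$, and that $u\le-m$ on a right neighbourhood of $a$ but on no left neighbourhood. Then
\[
\phi(a)+\int K(a-y)(u-u_a)(y)\,dy\ge0.
\]
\end{enumerate}
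\end{lem}

We record two consequences of iii). If $\phi$ is continuous and $u_{a,b}\in\mc S_\phi$ with $a<b$, then
\begin{equation}\label{eq:sign}
\phi(a)+\kappa(b-a)\ge0,\qquad\phi(b)+\kappa(b-a)\ge0.
\end{equation}
If $u\in\mc S_\phi$, if $a=\inf\{z:u\le-m\text{ on }(z,\infty)\}$ is finite, and if $\phi=0$ near $a$, then
\begin{equation}\label{eq:rigid}
u=u_a.
\end{equation}

\begin{lem}\label{lem:init}
Let $b_0-a_0\ge1$, and let $\psi$ be integrable, with $\psi\ge\lambda$ on $[a_0,b_0]$ and $\psi=0$ elsewhere. Then $\mu^{-\psi}(\sigma^{0,N}\notin U)$ is negligible for every neighbourhood $U$ of $u_{a_0,b_0}$.
\end{lem}

\begin{lem}\label{lem:cloud}
For every integrable $\phi$ with compact support there is $A$ such that $\sum_{|x|\ge AN}|\mu^\phi(\sigma_x)-m|=o(N)$.
\end{lem}

\subsection{Energy estimate}

\begin{definition}
A protocol consists of numbers $a_0<o<b_1<b_0$, a function $\psi$ as in Lemma \ref{lem:init}, and fields $\phi_t\in C_c^\infty(\RR)$, $t\le T$. We require that $t\mapsto\phi_t$ is non-decreasing and takes finitely many values, that $\phi_0\ge-\psi$, and that
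\begin{equation}\label{eq:block}
\phi_t(b_1)+\kappa(b_1-o)<0\quad\text{for all }t.
\end{equation}
\end{definition}

Fix a protocol. We start the dynamics from $\mu^{-\psi}$, speed it up by $N^{1+s}$, and apply the field $h=h^{\phi_t}$ at time $t$. Let $\mu_t$ be its law and $f_t=d\mu_t/d\mu^{\phi_t}$.

By reversibility, $f_t$ evolves under the semigroup while the field is constant. When the field changes, it is multiplied by a decreasing function. Since the dynamics is attractive, \emph{$f_t$ is a decreasing function of $\sigma$}. Moreover $|\log f_t|\le CN^{1-s}$, and for fixed $N$ the sum $\sum_x\|\partial_xf_t\|_\infty$ is bounded on $[0,T]$ (see \cite[Theorem I.3.9]{Lig}). Define the \emph{current}
\[
\gamma_x=-(1-\eta_x)\,p_x^h\,\frac{\partial_xf_t}{f_t}\in[0,1].
\]
Reversibility gives
\begin{equation}\label{eq:cont}
\frac d{dt}\mu_t(g)=N^{1+s}\sum_x\mu_t(\gamma_x\partial_xg).
\end{equation}
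Consider the pure jump process $\tilde\sigma(t)$, started from $\mu^{-\psi}$, which flips the spin at $x$ at rate $N^{1+s}\gamma_x$. Its total rate is bounded, so by \eqref{eq:cont} its law at time $t$ is also $\mu_t$. Its trajectories are increasing. By the FKG inequality $\mu_T$ is stochastically smaller than $\mu^{\phi_T}$. Hence Lemma \ref{lem:cloud} gives $A$ such that
\begin{equation}\label{eq:far}
\EE\big[\text{number of flips of $\tilde\sigma$ outside }[-AN,AN]\big]=o(N).
\end{equation}
The entropy $\mu_t(\log f_t)$ decreases at rate $N^{1+s}\sum_x\mu_t(\gamma_x|\partial_x\log f_t|)$, and $|\partial_x\log f_t|\ge\gamma_x$. Together with \eqref{eq:far} this yields
\begin{equation}\label{eq:energy}
\int_0^T\sum_x\mu_t\big[(N^s\gamma_x)^2\big]dt\le C,\qquad
\int_0^T\sum_x\mu_t\big[N^s\gamma_x\big]dt\le C'.
\end{equation}
The constant $C$ depends only on the number of fields and on the $L^1$ norms of $\psi$ and of the $\phi_t$.

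\subsection{Tightness}
Let $\mc D$ be the set of droplets $u_{a,b}$ with $a_0\le a\le b\le b_0$ such that $a\ge o$ or $b\ge b_1$.

\begin{prop}\label{prop:macro}
Let $\ve>0$. Outside an event of negligible probability, the profile at scale $N$ is within $\ve$ of $\mc D\cap\mc S_{\phi_t}$ for all $t\le T$. This holds for $\tilde\sigma$ and for the Glauber dynamics. If moreover $a_0<0<o$ and $\phi_t(0)+\kappa(b_1)<0$ for all $t$, we may add the condition $a\le0$ to the definition of $\mc D$.
\end{prop}

\begin{proof}
In a time $N^{-3}$ the profile of either process moves by less than any fixed amount, outside a negligible event. It is thus enough to consider a grid of times with this mesh, on which the two processes have the same marginals. By \eqref{eq:forb} the profile stays close to $\mc S_{\phi_t}$. By Lemma \ref{lem:init} it starts close to $u_{a_0,b_0}$.

Parametrize the trajectory of $\tilde\sigma$ by $\int e^{-|x|}\tilde\sigma^{0,N}(x)dx$. By the Arzel\`a--Ascoli theorem it suffices to prove the following. If $v_\xi$ is a continuous increasing path in $\bigcup_t\mc S_{\phi_t}$ starting from $u_{a_0,b_0}$, then it stays in $\mc D$.

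We have $|v_\xi|\le m$. Suppose that $v_\xi=-m$ near some point $z$. For $\xi'\le\xi$ let $(a_{\xi'},b_{\xi'})$ be the largest interval containing $z$ on which $v_{\xi'}=-m$. Its endpoints are left continuous in $\xi'$ because the path is continuous. They are right continuous by Lemma \ref{lem:sub} ii). So each $a\in(a_0,a_\xi)$ equals some $a_{\xi'}$, and Lemma \ref{lem:sub} iii) gives
\[
\int_{-\infty}^aK(a-y)(m-v_\xi(y))\,dy\le\int_{-\infty}^aK(a-y)(m-v_{\xi'}(y))\,dy<\infty.
\]
If $a$ is a Lebesgue point of $v_\xi$, this forces $v_\xi(a)=m$. The same applies on the right, so $v_\xi$ is a droplet.

Droplets form a closed set, and by ii) an interval of minus phase partly survives a small increase of $\xi$. Hence the whole path consists of droplets, whose walls move continuously until they meet. By \eqref{eq:sign} and \eqref{eq:block}, the right wall cannot reach $b_1$ while $a\le o$. Under the additional assumption, the left wall cannot reach $0$ for the same reason.
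\end{proof}

In the rest of this section, for finite $N$, we define $X$ and $\rho$ by restricting $S$ to the window $[(a_0-1)N,oN]$. Then $X$ is an increasing local function and \eqref{eq:dX} still holds. If the profile is close to $u_{a,b}\in\mc D$, then $X/N$ is close to $a\wedge o$.

\begin{prop}\label{prop:micro}
Let $a_1<o$ and $\ve>0$. There are $\delta,c,C>0$ such that, for $R\le\delta N$ and $t\le T$,
\[
\mu_t\big(X\le a_1N,\ \Delta(\sigma^{X,R})>\ve\big)\le Ce^{-cR^{1-s}}
\]
up to a term which is negligible in $N$. In particular, all the moments of $\rho\,\one_{\{X\le a_1N\}}$ are bounded uniformly in $N$ and $t$.
\end{prop}

\begin{proof}
We may assume that $\ve\le\ve_0/8$ and that $R$ is a power of two. Consider the compact set of profiles $u$ such that
\begin{equation}\label{eq:badset}
\Delta(u)\ge\ve,\qquad\Delta(u(2^k\cdot))\le\ve\ \ (1\le k\le k_0),\qquad\int_0^zu\le0\ \ (|z|\le2^{k_0}).
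\end{equation}
For $k_0=\infty$ it does not meet $\mc S_0$. Indeed, such a $u$ is minus-like at $(z,z)$ for all $z\ge2$, so $u\le-m$ on $(1,\infty)$. By \eqref{eq:rigid} it is a step. The last condition gives $u=u_0$, which contradicts the first one. By compactness, \eqref{eq:badset} is disjoint from $\mc S_0$ for some finite $k_0$. Let $A,c$ be the corresponding constants in \eqref{eq:forb}.

Put $\delta_0=\frac12\min(1,o-a_1)$. Take $\delta\le2^{-k_0}\delta_0$ so small that the fields of the protocol satisfy the condition of Definition \ref{def:S}, with $\phi=0$, at all scales $R\le\delta N$. By Proposition \ref{prop:macro} we may restrict attention to the configurations in $\{X\le a_1N\}$ such that $\Delta(\sigma^{X,R})\le\ve$ for $\delta N\le R\le\delta_0N$, and $S_{X+z}-S_X\le-m|z|/2$ in the window for $|z|\ge\delta N$.

Among these, let $E_{x,R}$ be the event that $X=x$ and that $R$ is the largest dyadic scale below $\delta N$ at which $\Delta>\ve$. On $E_{x,R}$ the profile $\sigma^{x,R}$ satisfies \eqref{eq:badset}, and $S_{x+z}-S_x\le-m|z|/2$ for $|z|\ge2R$. Let $B_{x,R}$ be the set of configurations which agree outside $[x-AR,x+AR]$ with an element of $E_{x,R}$. On $B_{x,R}$ we have $|X-x|\le CR$. Conditioning on the spins outside this interval gives
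\[
\sum_x\mu_t(E_{x,R})\le e^{-cR^{1-s}}\sum_x\mu_t(B_{x,R})\le CR\,e^{-cR^{1-s}}.
\]
It remains to sum over the dyadic scales.
\end{proof}

\begin{lem}\label{lem:back}
Let $a_1<o$ and $G=(X/N)\wedge a_1$. Along the Glauber dynamics, $\sup_{t\le t'\le T}(G_t-G_{t'})$ tends to zero in probability.
\end{lem}

\begin{proof}
The time reversed process has rates $c_x^hf_t(\sigma^x)/f_t(\sigma)$. Subtract Dynkin's formulas for the two time directions. We find that $2(G_{t'}-G_t)$ equals
\[
N^{1+s}\int_t^{t'}\sum_xc_x^h\Big(1-\frac{f(\sigma^x)}{f(\sigma)}\Big)\big(G(\sigma^x)-G(\sigma)\big)
\]
plus increments of a forward and of a backward martingale. The integrand is non-negative, since $f$ decreases and $G$ increases. Both martingales have variance $N^{1+s}\int_0^T\sum_x\mu_t[c_x^h(\partial_xG)^2]dt$. This is $O(N^{s-1})$ by \eqref{eq:dX} and the last two propositions, used with a slightly larger $a_1$. Doob's inequality concludes the proof.
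\end{proof}

\subsection{Characterization of limit points}
By Lemma \ref{lem:uniq} there is a constant $\varpi$ such that $\langle\theta,\zeta\rangle=\varpi\langle\theta,1\rangle$ for every harmonic form. We put $\varpi=0$ if there is no non-zero harmonic form. Let
\[
F_t=\frac1{2m}\int\phi_t'\,\sigma^{0,N}.
\]
If the profile is close to $u_{a,b}$, then $F_t$ is close to $\phi_t(a)-\phi_t(b)$.

\begin{prop}\label{prop:key}
Let $\Phi(t,a)$ be smooth. Assume that $\Psi=\partial_a\Phi$ is non-negative and vanishes for $a\ge a_1$, where $a_1<o$. Evaluate $\Phi$ and $\Psi$ at $(t,X/N)$, and consider subsequential limits
\begin{gather*}
V=\lim\Big\{\mu_T(\Phi)-\mu_0(\Phi)-\int_0^T\mu_t(\partial_t\Phi)dt\Big\},\\
w=\lim\int_0^T\mu_t(\Psi)dt,\qquad W=\lim\int_0^T\mu_t(\Psi F_t)dt.
\end{gather*}
Then
\[
|\varpi V-2W|\le\|\zeta_0\|_\infty\|\Psi\|_\infty(b_0-b_1),\qquad0\le V\le C\sqrt w.
\]
The constant $C$ depends on the protocol only through the first constant in \eqref{eq:energy}.
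\end{prop}

\begin{proof}
\textbf{First step: the limit measures.} Define finite measures on $\Omega$ by
\[
\mathsf n^N(g)=\int_0^T\mu_t\big[\Psi\,g(\tau_X\sigma)\big]dt,\qquad
\mathsf j_x^N(g)=\int_0^T\mu_t\big[\Psi\,N^s\gamma_{X+x}\,g(\tau_X\sigma)\big]dt.
\]
Along a further subsequence they converge weakly to measures $\mathsf n$ and $\mathsf j_x$. By \eqref{eq:energy} and the Cauchy--Schwarz inequality, each $\mathsf j_x$ has a density $j_x$ with respect to $\mathsf n$. Moreover $\sum_x\mathsf n(j_x^2)\le C$ and $\sum_x\mathsf n(j_x)<\infty$.

We shall repeatedly pass to the limit as follows. On $\{\rho\le n\}$, the displacement of $X$ under one or two flips is a local function of $\tau_X\sigma$. The contribution of $\{\rho>n\}$, even weighted by a power of $\rho$, is uniformly small for large $n$. This follows from Proposition \ref{prop:micro}, combined with \eqref{eq:energy} for terms containing the current. Also, a flip changes $\Psi$ by $O(\rho/N)$, and $p_x^h\to p_x$ uniformly.

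Suppose that $w>0$. Let $\nu_0=\mathsf n/w$, and let $\nu$ be the sum of its translates. By Proposition \ref{prop:micro}, $\nu_0$ lives on $\Omega_*\cap\{X=0\}$ and has the decay required of a wall measure. The measure $(c_x^h-\gamma_x)\mu_t$ is invariant under the flip at $x$. The term containing $\gamma_x$ disappears in the limit, by \eqref{eq:energy}. Therefore $\nu$ is Gibbs, and it is the wall measure.

Define $\theta_x$ on $\{X=0,\sigma_x=-1\}$ by $\mathsf j_x=(1-\eta_x)p_x\theta_x\,\nu_0$. Extend it so that $\theta_x=\theta_0\circ\tau_x$ and $\theta_x$ does not depend on $\sigma_x$. Then item i) of Definition \ref{def:form} holds. If $w=0$, all the limit measures vanish, and the pairings with $\theta$ below are read as zero.

\smallskip
\textbf{Second step: $\theta$ is harmonic.} On $\{\sigma_x=\sigma_y=-1\}$ we have
\[
\partial_xf_t(\sigma)+\partial_yf_t(\sigma^x)=\partial_yf_t(\sigma)+\partial_xf_t(\sigma^y).
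\]
Multiplied by $\mu^{\phi_t}$, this is a linear relation between $\gamma_x\mu_t$, $\gamma_y\mu_t$ and their images under the flips at $y$ and $x$. Its coefficients are ratios of products of flip rates. In the limit we get the same relation with $\theta$ in place of $-N^s\partial f_t$ and $\nu$ in place of $\mu^{\phi_t}$. This is item ii).

Let $g$ be local and $G=g(\tau_X\sigma)$. Apply \eqref{eq:cont} to the bounded function $\Psi G$, integrate in time and divide by $N$. We obtain
\begin{equation}\label{eq:div}
\langle\theta,\partial G\rangle=0.
\end{equation}
By the Gibbs property and translation invariance, the left-hand side equals $\nu_0[g\sum_x(\eta_x-p_x)\theta_x]$. As $g$ is arbitrary, item iii) follows.

\smallskip
\textbf{Third step: no current is lost.} Formula \eqref{eq:cont} applied to $\Phi$ gives
\begin{equation}\label{eq:V}
V=\lim\int_0^T\sum_x\mu_t\big[\Psi N^s\gamma_x\partial_xX\big]dt=\langle\theta,\partial X\rangle.
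\end{equation}
The bound $0\le V\le C\sqrt w$ follows from \eqref{eq:dX} and the Cauchy--Schwarz inequality.

Use \eqref{eq:div} with $g=\sum_y(1-|y|/n)_+\sigma_y$. On $\Omega_*$ we have $\partial_xG\to2-2m\,\partial_xX$ as $n\to\infty$, and $|\partial_xG|\le2+2\partial_xX$. By dominated convergence,
\begin{equation}\label{eq:mass}
\langle\theta,1\rangle=mV.
\end{equation}

We now count the flips of $\tilde\sigma$, using Proposition \ref{prop:macro}. Until $X_t$ exceeds $a_1N$, the number of flips that have occurred in $[-AN,oN]$ is $m(X_t-X_0)+o(N)$, uniformly in $t$. The number that have occurred in $[oN,AN]$ is at most $m(b_0-b_1)N+o(N)$. The function $t\mapsto\Psi(t,X_t/N)$ has bounded variation, because $X_t$ increases. An integration by parts, together with \eqref{eq:far} and \eqref{eq:V}, gives
\[
\limsup\int_0^T\sum_x\mu_t\big[\Psi N^s\gamma_x\big]dt\le mV+m\|\Psi\|_\infty(b_0-b_1).
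\]
Comparing with \eqref{eq:mass}, we conclude that
\begin{equation}\label{eq:tight}
\lim_{n\to\infty}\limsup_N\sum_{|x|>n}\mathsf j_x^N(1)\le m\|\Psi\|_\infty(b_0-b_1).
\end{equation}

\smallskip
\textbf{Final step: the force.} We compute in two ways
\[
I_N=N^s\int_0^T\mu\big[w_{\phi_t}\Psi\,(f_t-f_t\circ\tau_{-1})\big]dt.
\]
First we move the translation onto $w_{\phi_t}\Psi$. We have
\[
\frac{w_{\phi_t}\circ\tau_1}{w_{\phi_t}}=\exp\Big\{\sum_x(h_{x-1}-h_x)\sigma_x\Big\}=1-2mN^{-s}F_t+o(N^{-s}).
\]
Outside a negligible event, $\Psi\circ\tau_1=\Psi+O(1/N)$. Since $s<1$, it follows that $I_N\to2mW$.

Next, $\iota_x\sigma$ tends to $\sigma$ as $x\to+\infty$ and to $\tau_{-1}\sigma$ as $x\to-\infty$. The configurations $\iota_x\sigma$ and $\iota_{x+1}\sigma$ differ by an exchange of the spins at $x$ and $x+1$. Hence
\[
f_t(\sigma)-f_t(\tau_{-1}\sigma)=\sum_x\one_{\{\sigma_x=-1\}}\big[\partial_{x+1}f_t(\iota_x\sigma)-\partial_xf_t(\iota_{x+1}\sigma)\big].
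\]
We change variables in each term, using that the image of $\mu$ under $\iota_x$ has density $\varrho\circ\tau_x$. Uniformly in $x$, the map $\iota_x$ multiplies $w_{\phi_t}$ by $1+o(1)$. It changes $\Psi$ by $o(1)$ when the profile is close to $\mc D$. By \eqref{eq:far}, \eqref{eq:energy} and Proposition \ref{prop:macro}, these errors vanish in the limit. Recalling \eqref{eq:zeta}, we get
\[
I_N=\sum_x\mathsf j_x^N(\zeta_x)+o(1).
\]
Thus \eqref{eq:tight} gives $|2mW-\langle\theta,\zeta\rangle|\le m\|\zeta_0\|_\infty\|\Psi\|_\infty(b_0-b_1)$. Finally, $\langle\theta,\zeta\rangle=\varpi mV$ by \eqref{eq:mass}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:M}}
It suffices to show that $\varpi>0$, for then $M=2/\varpi$. Take $T=1$, $a_0=-1$, $o=0$, $b_0=2$, $b_1=2-d$ with $d$ small, and $\psi=\lambda\one_{[-1,2]}$. Take a time independent field $\phi\ge-\psi$, with $L^1$ norm bounded uniformly in $d$, such that $\phi=1$ on $[-1,0]$, $\phi\le0$ on $[1,2]$ and $\phi(b_1)=-\lambda$. Let $\Phi$ be time independent, with $\Psi=1$ for $a\le-1/2$.

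Then $W\ge w$. Since $X$ increases along $\tilde\sigma$, we also have $2V+w\ge1$. If $\varpi\le0$, Proposition \ref{prop:key} gives $w\le Cd$ and $V\le C\sqrt d$. This is a contradiction for small $d$. \qed

\subsection{Proof of Theorem \ref{thm:hydro}}\label{sub:end}
We couple all the processes by using the same clocks and the same uniform variables. An order $\sigma\ge\sigma'$ between processes in the fields $h$ and $h'$ then persists as long as
\begin{equation}\label{eq:order}
\sum_yJ_{xy}(\sigma_y-\sigma_y')\ge h_x'-h_x\quad\text{for all }x.
\end{equation}
Fix a smooth non-decreasing $\chi$ with $\chi=0$ on $(-\infty,0]$, $\chi(1/2)=1/2$ and $\chi=1$ on $[1,\infty)$. Statements about the profile at scale $N$ are understood up to an error that vanishes in the weak topology.

\smallskip
\textbf{First step: the droplet does not shrink too slowly.} Let $\bar r$ be smooth and positive on $[0,T]$, with $\bar r(0)>1$ and $0\le-\bar r'<M\kappa(2\bar r)$. Fix $b_0$ large and $\delta<\min\{\bar r(0)-1,\bar r(T)/2\}$. For small $d$ take $a_0=-1$, $o=1$, $b_1=b_0-d$, and the initial field $-\psi-\lambda\one_{[1,b_0]}$. We can choose the fields of a protocol such that
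\begin{align*}
&\phi_t(x)<\kappa(\bar r(t)-x)-\kappa(b_0-1-x)&&\text{for }x\le0,\\
&M\phi_t(x)\ge-\bar r'(t)&&\text{for }0\le x+\bar r(t)\le\delta,
\end{align*}
with a uniform gap in the first inequality on the support. We also take $\phi_t=-\lambda$ on $[0,b_1]$ and $\phi_t\le0$ on $[b_1,\infty)$. Call this process $\sigma^-$. The additional assumption of Proposition \ref{prop:macro} holds, so the profile of $\sigma^-$ remains equal to $-m$ on $[0,b_0-1]$.

Apply Proposition \ref{prop:key} on $[0,t]$ to $\Phi=\chi((a+\bar r)/\delta)$. Here $\mu_0(\Phi)\to1$ and $\partial_t\Phi=\bar r'\Psi$. On the support of $\Psi$ we have $MF+\bar r'\ge-o(1)$ outside a negligible event. Therefore $\liminf\mu_t(\Phi)\ge1-Cd/\delta$. We use this on a finite grid of times and apply Lemma \ref{lem:back}. With probability at least $1-O(d)-o(1)$, the profile of $\sigma^-$ equals $m$ on $(-\infty,-\bar r(t)]$ for all $t\le T$.

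Let $\check\sigma^-$ be the process given by the mirror construction. By the FKG inequality we may start with $\sigma\ge\sigma^-$ and $\sigma\ge\check\sigma^-$. While both orders hold, the profile of $\sigma-\sigma^-$ is at least $2m$ on $[\bar r(t),b_0-1]$. The first condition on $\phi_t$ then gives \eqref{eq:order}, and the same is true for $\check\sigma^-$. So neither order is ever broken. Letting $d\to0$, we see that with probability tending to one the profile of $\sigma$ is at least $u_{-\bar r(t),\bar r(t)}$ for all $t\le T$.

\smallskip
\textbf{Second step: the droplet does not shrink too fast.} Let now $T<t_*$. Let $\bar r$ be smooth and positive, with $\bar r(0)<1$ and $-\bar r'\ge M(\kappa(2\bar r)+2\ve)$ for some $\ve>0$. Fix $\delta<1-\bar r(0)$. For small $d$ take $a_0=-1$, $o=-\bar r(T)/2$, $b_1=-d$, $b_0=0$, and the initial field $-\psi\one_{[-1,0]}$. Put
\[
k_t(x)=\kappa(d-x)-\kappa(\bar r(t)-x).
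\]
On $[-1,0]$ this function is positive, smaller than $\psi$, and decreasing in $t$. We choose the fields $\phi_t\le0$, supported in $[-1,0]$, so that $\phi_t>-k_t$ there with a uniform gap, and $\phi_t\le-k_t+\ve$ on $[-\bar r(0)-\delta,-d]$. Condition \eqref{eq:block} holds for small $d$, because $\kappa(2d)\to\infty$. Call this process $\sigma^+$.

Let $\Phi=\chi((a+\bar r+\delta)/\delta)$, so that $\mu_0(\Phi)\to0$. Suppose that $u_{a,b}\in\mc D\cap\mc S_{\phi_t}$ and $\Psi(t,a)\ne0$. Then $a\le-\bar r(t)$ and $b\ge-d$. For small $d$, \eqref{eq:sign} gives
\[
\phi_t(a)-\phi_t(b)\le-k_t(a)+\ve+\kappa(-d-a)\le\kappa(2\bar r(t))+2\ve.
\]
Proposition \ref{prop:key} now yields $\limsup\mu_t(\Phi)\le Cd/\delta$. As before, with probability at least $1-O(d)-o(1)$, the profile of $\sigma^+$ equals $-m$ on $[-\bar r(t),-d]$ and $m$ on $[0,\infty)$ for all $t\le T$.

Start with $\sigma\le\sigma^+$ and $\sigma\le\check\sigma^+$, where $\check\sigma^+$ is the mirror process. While both orders hold, the profile of $\sigma^+-\sigma$ is at least $2m$ on $[d,\bar r(t)]$. Since $\phi_t>-k_t$, condition \eqref{eq:order} holds and the orders persist. Letting $d\to0$, the profile of $\sigma$ is at most $-m$ on $[-\bar r(t),\bar r(t)]$ for all $t\le T$.

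\smallskip
\textbf{Final step.} The law of $\sigma$ has a decreasing density with respect to $\mu$. By \eqref{eq:forb} and Lemma \ref{lem:sub} i), its profile is at most $m$, uniformly on bounded time intervals. The curves of the first step approximate $r$ uniformly on any $[0,T]$. Those of the second step do so for any $T<t_*$. The theorem follows. \qed

\section{Proof of the equilibrium estimates}\label{sec:eq}

\subsection{Concentration on minimizers}
Let $I$ be a bounded interval and $g\in L^1(I)$. For $v:I\to\{-m,m\}$ put
\[
\mc F_g(v)=\frac14\iint_{I^2}K(x-y)(v(x)-v(y))^2\,dx\,dy-\int_Igv.
\]

\begin{prop}\label{prop:LD}
Consider the Ising model on $RI\cap\ZZ$ with free boundary condition, in a field such that $R^sh_{\lceil R\cdot\rceil}\to g$ in $L^1(I)$. For every weak neighbourhood of the set of minimizers of $\mc F_g$ there is $c>0$ such that, for large $R$, the profile on $I$ lies outside it with probability at most $e^{-cR^{1-s}}$.
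\end{prop}

\begin{proof}
Let $v$ be such that, along a subsequence, each of its neighbourhoods has probability $e^{-o(R^{1-s})}$. By compactness it suffices to show that $v$ is a minimizer.

\smallskip
\textbf{First step: $|v|=m$ and $\mc F_g(v)<\infty$.} Let $L\in[2R|I|,4R|I|)$ be a power of two. Let $\PP_L$ be the zero field Ising measure on $\ZZ/L\ZZ$ with the periodized couplings $J^L$. Our measure has density at most $e^{CR^{1-s}}$ with respect to a marginal of $\PP_L$.

Put $\mc E(g')=\sum_{\{x,y\}}J^L_{xy}(g'_x-g'_y)^2$. Since $K$ is a positive mixture of exponentials, $\PP_L$ is reflection positive. Gaussian domination \cite{FILS} states that $\EE_L[e^{\mc E(\sigma,g')}]\le e^{\mc E(g')/2}$ for every real $g'$. Let $q$ be a quadratic form of rank at most $n$ with $0\le q\le\mc E$. Integrating over a Gaussian $g'$ gives $\EE_L[e^{q(\sigma)/4}]\le2^{n/2}$, so that
\begin{equation}\label{eq:GD}
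\PP_L\big(q(\sigma)\ge2n+4t\big)\le e^{-t}.
\end{equation}

Let $P_j$ be the average over dyadic blocks of length $2^j$, and let $\|\cdot\|_p$ be the normalized norms. By Jensen's inequality, a fixed multiple of the form
\[
q_j(\sigma)=\sum_{x,y}(|x-y|+2^j)^{-1-s}(P_j\sigma_x-P_j\sigma_y)^2
\]
is smaller than $\mc E$. Its rank is at most $L2^{-j}$. By \eqref{eq:GD}, outside an event of probability $e^{-R^{1-s}}$ for our measure, we have for all $j$
\begin{equation}\label{eq:qj}
q_j(\sigma)\le C(R2^{-j}+R^{1-s}),\qquad\|P_j\sigma-P_{j+1}\sigma\|_2^2\le C2^{js}(2^{-j}+R^{-s}).
\end{equation}

Raoufi's theorem \cite[Theorem 1]{Rao} states that, for summable, irreducible and translation invariant ferromagnetic couplings, every translation invariant Gibbs probability measure is a mixture of the plus and minus states. The same follows for periodic ones, since they are dominated by a multiple of their average. Given $\ve>0$, the ergodic theorem provides arbitrarily large $j_0$ such that $||P_{j_0}\sigma|-m|$ has mean less than $\ve$ in these states.

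Consequently, in a long enough interval, the spatial average of this function has conditional expectation less than $\ve$ for every boundary condition. Otherwise, averaging over translations by multiples of $2^{j_0}$ would produce a periodic Gibbs state violating the bound. Cut the circle into such intervals. Azuma's inequality gives
\[
\PP_L\big(\||P_{j_0}\sigma|-m\|_1>2\ve\big)\le e^{-cL}.
\]
Sum the second bound in \eqref{eq:qj} from $j_0$ to the scale $2^j\approx\delta R$. Then let $R\to\infty$, $\delta\to0$, $j_0\to\infty$ and $\ve\to0$. We obtain $|v|=m$. The first bound in \eqref{eq:qj} at the scale $\delta R$, and Fatou's lemma, give $\mc F_g(v)<\infty$.

\smallskip
\textbf{Second step: minimality.} For $G\subset I$ let $v^G$ be $v$ with its sign changed on $G$. Then
\begin{equation}\label{eq:flip}
\mc F_g(v^G)-\mc F_g(v)=2\int_G\int_{I\setminus G}K(x-y)v(x)v(y)\,dx\,dy+2\int_Ggv.
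\end{equation}
Let $G$ be a finite union of intervals. The kernel $K\one_{G\times G^c}$ is integrable. So, when the profile is close to $v$, flipping the spins of $RG$ changes the energy by approximately $R^{1-s}$ times \eqref{eq:flip}. This flip is a bijection. If \eqref{eq:flip} were negative, a neighbourhood of $v$ would therefore have probability at most $e^{-cR^{1-s}}$. Hence \eqref{eq:flip} is non-negative.

Any competitor of finite energy is of the form $v^G$ with $\one_G\in W^{s,1}(\RR)$. Mollify $\one_G$ and apply the coarea formula. This gives finite unions of intervals $G_n$ with $\one_{G_n}\to\one_G$ in $L^1$ and with converging seminorms. By Scheff\'e's lemma we may pass to the limit in \eqref{eq:flip}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:sub}}
For an interval $I$ let $g_u(x)=\int_{I^c}K(x-y)u(y)dy$. The map $u\mapsto g_u\in L^1(I)$ is continuous. By the FKG inequality, a measure with decreasing density is, given the spins outside $RI$, stochastically smaller than the Gibbs distribution. Proposition \ref{prop:LD} therefore gives i), and also the following property of $u\in\mc S_\phi$:
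\begin{equation}\label{eq:S2}
\text{if $-m$ is the only minimizer of $\mc F_{\phi+g_u}$, then $u\le-m$ on $I$.}
\end{equation}

Let $a$ be an endpoint of $I$. The constant $-m$ minimizes $\mc F_g$ for $g=\pm g_{u_a}$. Indeed, extend $v$ by $\pm u_a$ outside $I$. Then $\int|v(x+z)-v(x)|dx\ge2m|z|$ for all $z$, with equality for $v=-m$. By linearity in $g$, the constant $-m$ also minimizes $\mc F_0$. Hence it is the only minimizer if $g<g_{u_a}$ on $I$, or if $g<0$ on $I$.

Suppose that the inequality of iii) fails. The integrand is non-positive near $a$. So the inequality still fails after a small neighbourhood of $a$ is removed from the integral. By continuity, $\phi+g_u<g_{u_a}$ on $I=(a-\delta,a)$ for small $\delta$. Now \eqref{eq:S2} contradicts the assumption on $a$.

For ii), by scaling we may take $z=0$ and $R=1$. The function $H(x)=\int_0^x(u+m/2)$ satisfies $H(y)-H(x)\le\ve_0-m(y-x)/2$ for $-1\le x\le y\le1$. Given $|x_0|\le1/2$, let $x_-$ minimize $H$ on $[-1,x_0-\ve_0]$, and let $x_+$ maximize it on $[x_0+\ve_0,1]$. The interval $I=(x_-,x_+)$ has length at most $C\ve_0$. The mean of $u$ is at most $-m/2$ on every subinterval of $[-1,1]\setminus I$ adjacent to $I$. Since $K$ is monotone, $g_u\le C-c\,\ve_0^{-s}$ on $I$. For small $\ve_0$ we get $\phi+g_u<0$, and \eqref{eq:S2} applies. \qed

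\medskip
By ii), no element of $\mc S_0$ lies in the closure of the set of profiles that are minus-like at $(0,1)$ but not at $(0,1/2)$. Hence there are $A_0,c>0$ with the following property. For large $R$, under a zero field Gibbs distribution on $[z-A_0R,z+A_0R]$ with any boundary condition,
\begin{equation}\label{eq:descent}
\PP\big(\sigma\text{ is minus-like at $(z,R)$ but not at }(z,R/2)\big)\le e^{-cR^{1-s}}.
\end{equation}
The same holds with plus in place of minus. Under $\mu$, almost every configuration is plus-like at all large scales. Summing \eqref{eq:descent} over the scales, we obtain
\begin{equation}\label{eq:plus}
\mu\big(\sigma\text{ is not plus-like at }(z,R)\big)\le Ce^{-cR^{1-s}}.
\end{equation}

\subsection{Proof of Lemma \ref{lem:init}}
Let $u$ be a profile none of whose neighbourhoods has negligible probability. By compactness it suffices to show that $u=u_{a_0,b_0}$. We have $u\in\mc S_{-\psi}$ and $-u\in\mc S_\psi$, so that $|u|\le m$.

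Take $I=(a_0,b_0)$ and the exterior profile $m$. If $G=\{v=-m\}$, the energy of $v$ is, up to a constant,
\[
2m^2\int_G\int_{G^c}K-2m\int_G\psi\ \ge\ 2m\lambda_0|G|^{1-s}-2m\int_G\psi.
\]
This follows from the Riesz rearrangement inequality, and equality holds for intervals. Since $|I|\ge1$, we have $|I|^{1-s}-|G|^{1-s}\le|I|-|G|$. Hence $G=I$ is the only minimizer. This remains true for the exterior profile $u\le m$. By \eqref{eq:S2}, $u=-m$ on $I$.

The density of $\mu^{-\psi}$ with respect to $\mu$ is at most $e^{CN^{1-s}}$. By \eqref{eq:plus}, there is $R$ such that $u$ is plus-like at $(z,R)$ for all $z$. By Lemma \ref{lem:sub} ii), $u=m$ outside a compact set. Since $-u$ is not a step, \eqref{eq:rigid} and its mirror image show that $u=m$ outside $I$. \qed

\subsection{A coupling in the bulk}
Let $\ell$ be a large integer and $\Lambda=\{x:n_1\le|x|\le n_2\}$, where $n_1\ge\ell^3$ and $n_2$ is at most a fixed power of $\ell$. Attach a sign to each half-line. A configuration is \emph{regular} if, on every interval of length at least $\sqrt\ell$ in $\{n_1/2\le|x|\le2n_2\}$, its mean has that sign and has modulus at least $m/2$.

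Let $Q$ be the even function equal to $K$ on $[\ell,\infty)$, and on $[0,\ell]$ to the tangent of $K$ at $\ell$. It is positive definite by P\'olya's criterion. Moreover $Q\le K$, $Q(0)\asymp\ell^{-1-s}$ and $\sum_zQ(z)\asymp\ell^{-s}$. The couplings $J'_{xy}=J_{xy}-Q(x-y)$, $x\neq y$, are non-negative and have range $\ell$.

We define a Markov kernel $\mc K$. Given $\sigma$, draw $h=Q*\sigma+\xi$ on $\Lambda$, where $\xi$ is a centered Gaussian vector with covariance $Q(x-y)$. Then redraw the spins of $\Lambda$ from the Gibbs distribution with couplings $J'$ and field $h$. By Bayes' formula, this is their conditional law given $h$ and the exterior spins. So $\mc K$ preserves every measure that is Gibbs, with zero field, in $\Lambda$.

\begin{lem}\label{lem:couple}
Let $\pi_1,\pi_2$ be probability measures. Assume that the probability of not being regular, and the total variation distance between $\pi_i\mc K$ and $\pi_i$, are negligible in $\ell$. Let $\Lambda^\circ$ be the set of sites at distance more than $2\ell^2$ from $\Lambda^c$. There is a coupling such that, uniformly in $y$ and up to a negligible term,
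\[
\PP(\sigma_y\ne\sigma_y')\le C\ell^4\sum_{z\notin\Lambda^\circ}(1+|y-z|)^{-1-s}.
\]
\end{lem}

\begin{proof}
The function $Q$ is a mixture of indicators of centered intervals. The radii outside $[\sqrt\ell,\ell^2]$ carry a vanishing fraction of its sum. Hence, for regular $\sigma$ and outside a negligible event, $h$ has the prescribed sign on $\Lambda$ and $|h|\ge2h_*$, where $h_*=c_0\ell^{-s}$. By symmetry we consider a site where this sign is plus.

Let $m_y(h)$ be the magnetization at $y$ for the couplings $J'$ on $[y-\ell^2,y+\ell^2]$, with free boundary condition. We claim that for constant fields
\begin{equation}\label{eq:sat}
m_0(2h_*)-m_0(h_*)\to0.
\end{equation}
Comparison with the plus boundary condition on a fixed large interval gives $m_0(2h_*)\le m+o(1)$. For the other bound, take $b=\lfloor\ell^{(1+3s)/4}\rfloor$. By Griffiths' inequalities, $m_0(h_*)$ is at least the mean magnetization of a free block of length $b$. We have $b^2Q(0)\to0$, so in this block $J'$ may be replaced by $J$. We have $b^sh_*\to0$, so by Proposition \ref{prop:LD} the profile of the block is close to $m$ or to $-m$. The second case is excluded by spin flip symmetry, because $bh_*\to\infty$. Thus $m_0(h_*)\ge m-o(1)$.

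Let $\Gamma(x)\ge0$ be the derivative of $m_0$ with respect to $h_x$ at the constant field $2h_*$. By the GHS inequality \cite{GHS}, these derivatives are non-increasing in non-negative fields. Therefore \eqref{eq:sat} gives $\sum_x\Gamma(x)=o(\ell^s)$, and for $h,h'\ge2h_*$
\[
m_y(h\vee h')-m_y(h\wedge h')\le\sum_x\Gamma(x-y)|h_x-h_x'|.
\]

Apply $\mc K$ to both configurations with the same $\xi$. Couple the new spins so that both lie between a sample with field $h\wedge h'$ and minus boundary condition, and a sample with field $h\vee h'$ and plus boundary condition. Let $\delta_j(y)$ be the probability of a disagreement at $y$ after $j\le\ell$ such steps. By Lemma \ref{lem:mix}, up to a negligible term,
\[
\delta_{j+1}\le k*\delta_j\quad\text{on }\Lambda^\circ,\qquad k=\Gamma*Q.
\]
For large $\ell$ we have $\sum k\le1/2$ and $k(z)\le C\ell^4(1+|z|)^{-1-s}$. Hence $\sum_{j\ge0}k^{*j}(z)\le C\ell^4(1+|z|)^{-1-s}$, and $\delta_\ell$ satisfies the announced bound. After $\ell$ steps the marginals are at a negligible distance from $\pi_1$ and $\pi_2$.
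\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cloud}]
Let $A$ be large and $|y|\ge2AN$. Take $\ell=\lceil|y|^{s/10}\rceil$, $n_1=\max(AN,\ell^3)$, $n_2=|y|^{3/s}$, and both signs plus. The measures $\mu$ and $\mu^\phi$ are preserved by $\mc K$. By \eqref{eq:plus} and the bound $w_\phi\le e^{CN^{1-s}}$, outside a negligible event $\sigma$ is plus-like at $(z,|z|/2A_0)$ for all $|z|\ge n_1/2$. Iterating \eqref{eq:descent} down to the scale $\sqrt\ell/2$ shows that $\sigma$ is regular, again outside a negligible event. Lemma \ref{lem:couple} gives
\[
|\mu^\phi(\sigma_y)-m|\le C\ell^4n_1|y|^{-1-s}.
\]
The sum over $|y|\ge2AN$ is $O(N^{1-3s/5})$.
\end{proof}

\section{Uniqueness for the cell problem}\label{sec:uniq}
In this section we prove Lemma \ref{lem:uniq}.

\subsection{Uniqueness of the wall measure}
Let $\nu$ be a wall measure. Take $n_1=\ell^3$, $n=\lceil\ell^{4/s}\rceil$ and $n_2=n^{3/s}$, with the sign plus on the left and minus on the right. Let $H$ be the event that $X=0$, that $\rho\le\ell$, and that the condition defining regularity holds in $\{\ell^2\le|x|\le n_2^2\}$.

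We claim that $\nu_0(H^c)$ is negligible. Outside a negligible event, $\rho\le\ell$ and $\sigma$ is minus-like at $(z,z)$ for all $z\ge\ell^2$. We apply \eqref{eq:descent} at the scales $z,z/2,\dots$ down to $\sqrt\ell/2$. If a configuration with $X=0$ and $\rho\le\ell$ is modified in one of the intervals involved, then $|X|\le Cn_2^2$. So each conditional bound is integrated over a set of polynomial $\nu$-measure. The left side is treated in the same way, and the claim follows.

Next, $\nu_0\mc K\le\nu\mc K=\nu$. Start $\mc K$ from an element of $H$. The new configuration has its wall at some $X'$ with $|X'|\le Cn_2$. Outside a negligible event it therefore belongs to the translate of $H$ by $X'$. It agrees with the old configuration on $(-\ell^3,\ell^3)$. Comparing the means on $\pm[\ell^2,2\ell^2]$ gives $|X'|<3\ell^2$, and then $X'=0$. Thus $\nu_0\mc K$ is at a negligible distance from $\nu_0$.

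Given two wall measures, we may now couple $\nu_0$ and $\nu_0'$ by Lemma \ref{lem:couple}. Under this coupling,
\[
\sum_{|x|\le n<|y|}J_{xy}\PP(\sigma_y\ne\sigma_y')\le C\big(\ell^7n^{-2s}+\ell^4n\,n_2^{-s}\big)\to0.
\]
So the Gibbs distributions on $[-n,n]$ with the boundary conditions $\sigma$ and $\sigma'$ have a ratio that tends uniformly to one, in probability.

Let $E$ be the event that $0$ is the last maximizer of $S$ on $[-n,n]$ and that $S_{\pm n}\le-mn/2$. Let $E'$ be the event that $S_z-S_n<mn/4$ for all $z\ge n$, and that $S_z-S_{-n-1}<mn/4$ for all $z<-n$. The first event depends on the spins in $[-n,n]$, and the second on the other spins. Their intersection is contained in $\{X=0\}$, and its probability tends to one. Given $E\cap E'$ and the exterior spins, the law inside is the Gibbs distribution conditioned on $E$. Hence $\nu_0=\nu_0'$.

It follows that $\nu$ is \emph{ergodic}: a set invariant under flips and translations is null or has a null complement. Indeed, the normalized restriction of $\nu$ to such a set is again a wall measure.

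\subsection{Uniqueness of harmonic forms}
\textbf{First step: an equation with positive coefficients.} Fix $y\ne0$ and all the spins other than $\sigma_0,\sigma_y$. Let $\pi_{ij}$ be the conditional probability of $\{\eta_0=i,\eta_y=j\}$. A superscript $i$ indicates the value of $\eta_0$. Put
\[
A_j=\frac{\pi_{0j}\pi_{1j}}{\pi_{0j}+\pi_{1j}},\qquad B_i=\frac{\pi_{i0}\pi_{i1}}{\pi_{i0}+\pi_{i1}},\qquad z_{ij}=\frac{A_jB_i}{\pi_{ij}}.
\]
Then $z_{i0}=A_0p_y^i$ and $z_{i1}=A_1(1-p_y^i)$. We have $p_y^0<p_y^1$, and similarly with $0$ and $y$ exchanged. Therefore
\[
\max(z_{00},z_{11})<\min(z_{01},z_{10}).
\]
Let $z_*$ be the midpoint of these two numbers. Put $q_y=z_*/A_0$ if $\eta_y=0$, and $q_y=1-z_*/A_1$ if $\eta_y=1$. In both cases $p_y^0<q_y<p_y^1$.

Let $\theta$ be a harmonic form. Apply $\partial_0$ to item iii) of Definition \ref{def:form} and use item ii). We get
\begin{equation}\label{eq:hodge}
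\theta_0=\mc A\theta_0+\mc B\theta_0,
\end{equation}
where, for functions $g$ that do not depend on $\sigma_0$,
\[
\mc Ag=\sum_{y\ne0}(q_y-\eta_y)\partial_yg,\qquad
\mc Bg=\sum_{y\ne0}\sum_{i=0,1}|p_y^i-q_y|\,(g\circ\tau_y)^i.
\]
Let $\hat\nu=p_0(1-p_0)\nu$. It gives the conditional weight $A_j$ to $\{\eta_y=j\}$. The flip at $y$ in $\mc A$ therefore has the same weight $z_*$ in both directions. Likewise $A_j|p_y^i-q_y|=|z_{ij}-z_*|$ is unchanged when $0$ and $y$ are exchanged. By translation invariance, $\mc B$ has a positive $\hat\nu$-symmetric kernel. Its row sums are at most $\sum_yJ_{0y}$, so it is bounded on $L^2(\hat\nu)$.

\smallskip
\textbf{Second step: integration by parts.} Let $\mc E_{\mc A}$ be the Dirichlet form of $\mc A$, given by the usual sum over flips. We claim that $\mc E_{\mc A}(\theta_0,\theta_0)<\infty$, and that
\begin{equation}\label{eq:weak}
\mc E_{\mc A}(g,\theta_0)+\hat\nu(g\theta_0)-\hat\nu(g\,\mc B\theta_0)=0
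\end{equation}
for every $g\in L^2(\hat\nu)$ of finite energy.

Let $\chi$ now be a Lipschitz function, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$, with values in $[0,1]$. Put $\chi_k=\chi(X(\sigma^{0,+})/k)\,\chi(X(\sigma^{0,-})/k)$. Since $|\partial_y\theta_0|\le\theta_y^0+\theta_y^1$, the function $\chi_k\sum_y|\partial_y\theta_0|$ is integrable. For bounded $g$ we may thus multiply \eqref{eq:hodge} by $g\chi_k$ and sum by parts. By the remarks preceding \eqref{eq:dX}, the terms in which the difference falls on $\chi_k$ are at most
\[
C\sum_y\nu\big[\theta_0|\partial_y\chi_k|\big]\le\frac Ck\,\nu\big[\theta_0\,\rho^2\one_{\{|X|\le2k+\rho\}}\big]=O(k^{-1/2}).
\]
Take $g=\theta_0\wedge n$, and let $k\to\infty$ and then $n\to\infty$. This shows that the energy of $\theta_0$ is finite. Formula \eqref{eq:weak} then follows by dominated convergence and truncation.

\smallskip
\textbf{Final step.} Let $\theta'$ and $\theta''$ be harmonic forms whose sum $\theta$ is not zero. If $\theta_0(\sigma)=0$, equation \eqref{eq:hodge} forces $\theta_0(\sigma^y)=\theta_y(\sigma)=0$ for all $y$. So $\{\theta_0=0\}$ is invariant under flips and translations, and $\theta_0>0$ almost everywhere.

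Put $v=\theta_0'/\theta_0$. The function $v^2\theta_0$ is a Lipschitz function of $(\theta_0',\theta_0'')$, so it has finite energy. Write \eqref{eq:weak} for $\theta'$ with $g=\theta_0'$, write it for $\theta$ with $g=v^2\theta_0$, and subtract. The result is
\[
\iint\theta_0(\sigma)\theta_0(\bar\sigma)\big(v(\sigma)-v(\bar\sigma)\big)^2\,\mathsf k(d\sigma,d\bar\sigma)=0,
\]
where $\mathsf k$ is the sum of the symmetric jump measure of $\mc A$ and the symmetric kernel of $\mc B$. It charges all flips and all translations. Hence $v$ is invariant, and it is constant by ergodicity. \qed

\appendix
\section{Mixing in a positive field}

\begin{lem}\label{lem:mix}
Let $\Lambda_k=[-k,k]\cap\ZZ$ and $n=\ell^2$. Let the couplings $0\le J'\le J$ have range $\ell$, and let $h\ge h_*=c_0\ell^{-s}$. The magnetization at $0$ in $\Lambda_{2n}$, with any boundary condition, differs by at most $Ce^{-c\ell}$ from that in $\Lambda_n$ with free boundary condition.
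\end{lem}

\begin{proof}
Put $b=\sum_{0<|z|\le\ell}|z|K(z)$ and $\xi=\ell+b/h_*$, so that $\xi\le C\ell$. By monotonicity it suffices to treat the plus condition on $\Lambda_n$ and the minus condition on $\Lambda_{2n}$.

\smallskip
\textbf{The plus condition.} The argument is a recursive form of the backbone expansion \cite{AF}. The boundary condition increases the field on the set $D$ of sites within distance $\ell$ of $\Lambda_n^c$. Put $\varphi(x)=e^{-{\rm dist}(x,D)/4\xi}$, and define $\epsilon_{xy}$ by
\[
\tanh\epsilon_{xy}=(e^{|x-y|/4\xi}-1)\tanh J'_{xy}.
\]
Then $\sum_y\epsilon_{xy}\le b/\xi\le h_*$. Consider any set of bonds in $\Lambda_n$, and two fields $g\le g'$ that agree outside $D$. Assume that $g_x$ is at least the sum of $\epsilon_{xy}$ over the bonds at $x$. We claim that the magnetizations satisfy $a_x'-a_x\le\varphi(x)a_x'$.

We use induction on the number of bonds. The claim is clear if $x\in D$ or if $x$ has no bond. Otherwise remove a bond $xy$, and subtract $\epsilon_{xy}$ from both fields at $x$. Write $\langle\cdot\rangle$ for the reduced model, $t=\tanh J'_{xy}$ and $t_1=\tanh\epsilon_{xy}$. Then
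\[
a_x=\frac{e+t_1}{1+t_1e},\qquad e=\frac{\langle\sigma_x\rangle+t\langle\sigma_y\rangle}{1+t\langle\sigma_x\sigma_y\rangle},
\]
and similarly with primes. By Griffiths' inequalities, the primed denominators are the larger ones. The induction hypothesis and the bound $t\varphi(y)\le(t+t_1)\varphi(x)$ give $e'-e\le\varphi(x)(e'+t_1)$. Hence $a_x'-a_x\le(e'-e)/(1+t_1e')\le\varphi(x)a_x'$. This proves the claim, and $\varphi(0)\le Ce^{-c\ell}$.

\smallskip
\textbf{The minus condition.} Open each bond between equal spins independently with probability $1-e^{-2J'_{xy}}$. Let $\mc C$ consist of $\Lambda_{2n}^c$ and the sites connected to it. Define $\mc C_k$ in the same way, using only paths that avoid $\Lambda_k$, and put
\[
Y_k=\sum_{x\in\mc C_k}\sum_{y\in\Lambda_k}J'_{xy}.
\]
Given $\mc C_k$, the other spins feel the boundary only through the bonds counted in $Y_k$. Flipping $\mc C$ is a bijection onto the configurations in which this boundary is plus. It multiplies the weight by at least $e^{2h_*|\mc C\setminus\mc C_k|}$, while the ratio of the two partition functions is at most $e^{2Y_k}$. By Jensen's inequality, $h_*\EE|\mc C\setminus\mc C_k|\le\EE Y_k$.

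A bond $xy$ contributes to at most $|x-y|$ of the $Y_j$. Hence $\sum_{j<k}Y_j\le\ell Y_k+b|\mc C\setminus\mc C_k|$. With $Z_k=\sum_{j\le k}\EE Y_j$, we get $Z_{k-1}\le\xi(Z_k-Z_{k-1})$. Since $Z_{2n}\le C\ell^3$,
\[
\PP(\mc C\cap\Lambda_n\ne\emptyset)\le Z_n/h_*\le C\ell^4(1+1/\xi)^{-n}\le Ce^{-c\ell}.
\]
On the complementary event, given $\mc C$, the remaining spins have the free boundary condition on a set containing $\Lambda_n$. Griffiths' inequalities complete the proof.
\end{proof}

\end{document}
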